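# Very free curves on Fano Fermat hypersurfaces and on all smooth hypersurfaces of dimension at least $3d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is an open question whether every smooth Fano hypersurface in positive characteristic is separably rationally connected. We prove that this holds for all Fermat hypersurfaces, which answers a question of Shen. We also prove it, in every characteristic, for every smooth hypersurface of degree $d$ and dimension at least $3d$. The same method shows that on every smooth hypersurface of dimension at least $2d$, the space of rational curves of degree $e\ge 2d^2$ is irreducible of the expected dimension.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic $p\ge0$, and let $X=V(F)\subset\mathbb P^n$ be a smooth hypersurface of degree $d\ge2$. It is Fano when $n\ge d$. A nonconstant map $f:\mathbb P^1\to X$ is *free* if $f^*T_X$ is globally generated, and *very free* if $f^*T_X$ is ample. The variety $X$ is *separably rationally connected* (SRC) if it carries a very free curve.

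**Question** ([Ti], [BMR], [LT]). Is every smooth Fano hypersurface SRC?

The answer is yes for $p=0$. For $p>0$ the Fano condition alone is not enough: Waldron and Witaszek [WW] recently found a smooth Fano fourfold with no free rational curve.

### Previous results

The following Fano hypersurfaces were known to be SRC for $p>0$.

- General ones (Zhu [Zh]).
- All smooth ones with $p>d$ and $n>d$, and those with $p>d=n$ under a further condition on $p$ (Starr–Tian–Zong [STZ]).
- All smooth ones with $p\ge d$ and $n\ge2d-1$, and some with $p=d-1$ (Beheshti–Mukhopadhyay–Riedl [BMR]).
- Quadrics, cubics, and quartics with $n\ge12$, in every characteristic [BMR].
- Fermat hypersurfaces with $n\ge2d+1$ [BMR], or with $d=q+1$ and $n\ge2q-1$, where $q$ is a power of $p$ (Conduché [Co]).

For $d\ge5$, these results give no bound on $n$ that works for all smooth hypersurfaces in every characteristic.

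The standard test case is the Fermat hypersurface of degree $q+1$ in $\mathbb P^{q+1}$. Shen [Sh, Question 1.4] asked whether it has a very free curve. Cheng [Ch] proved that its free curves have degree at least $q^{3/2}-q$, and noted that none was known for $q\ge5$.

### New results

**Theorem A.** *Let $p>0$, $p\nmid d$ and $n\ge d$. Then the Fermat hypersurface $x_0^d+\dots+x_n^d=0$ is SRC. If $d=q+1$ with $q$ a power of $p$, it has a very free curve of degree $q^2-q+1$.*

Write $\operatorname{Mor}_e(\mathbb P^1,X)$ for the space of morphisms of degree $e$. Below, "$p\nmid d$" includes $p=0$.

**Theorem B.** *Suppose $n\ge3d+1$, or $n\ge3d$ and $p\nmid d$. Then every smooth $X$ is SRC. More precisely, for each $e\ge3d^2+5d$, the space $\operatorname{Mor}_e(\mathbb P^1,X)$ is nonempty and its general member is very free.*

**Theorem C.** *For every smooth $X$, the space $\operatorname{Mor}_e(\mathbb P^1,X)$ is irreducible of the expected dimension $(n+1-d)e+n-1$ in each of these cases:*

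1. *$e\ge2d^2$, and either $n\ge2d+1$, or $n\ge2d$ and $p\nmid d$;*
2. *$p=0$, $n\ge4d$ and $e\ge1$.*

For *general* complex hypersurfaces with $n\ge d+2$, the conclusion of Theorem C is due to Riedl and Yang [RY]. For arbitrary smooth hypersurfaces, Browning–Vishe [BV] and Browning–Sawin [BS] need $n$ exponential in $d$, and $p=0$ or $p>d$. Hase-Liu [HL] recently reduced the number of variables in Birch's theorem over function fields to a quadratic function of $d$. Our bounds are linear.

The bound in case 1 is nearly optimal. For $d\ge3$ prime to $p$, the Fermat hypersurface in $\mathbb P^{2d-3}$ contains a $\mathbb P^{d-2}$. Maps to this subspace exceed the expected dimension once $e>d-2$.

We do not settle the Question for non-Fermat hypersurfaces below the range of Theorem B.

### Method

The starting point is the idea behind the study of extremal surfaces by Brosowsky, Page, Ryan and Smith [BPRS]. A *Frobenius form* $\sum a_{ij}x_i^qx_j$ is governed by a matrix, because $x\mapsto x^q$ has no cross terms. In particular, its restriction to a line has only four coefficients, so its zero locus contains unexpectedly many lines.

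These lines are usually not free. We show that they can become very free when pushed forward to a Fermat hypersurface of lower degree. A variant of this construction works for all $d$ and proves Theorem A.

For an arbitrary form, we construct a degeneration that removes the cross terms from $\nabla F$. The gradient then behaves like that of a Frobenius form, and we obtain a rank estimate (Theorem 6).

We insert this estimate into the function field circle method. The approach of bounding its exponential sums through singular loci comes from Pugin [Pu] and Sawin [Sa]; see also [HL]. Detecting non-free curves by a second exponential sum comes from [BS].

## 2. A criterion for freeness

Put $N=n+1$, and let $S_m$ be the space of binary forms of degree $m$.

**Lemma 1.** *Let $s\in\{1,2\}$ and $e\ge2$, and let $f\in S_e^N$ satisfy $F(f)=0$. Suppose that*
$$\mu_f:S_{e-s}^N\to S_{de-s},\qquad g\mapsto\sum_i g_i\,(\partial_iF)(f)$$
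*is surjective. Then $f$ is a morphism $\mathbb P^1\to X$ of degree $e$. It is free if $s=1$ and very free if $s=2$.*

*Proof.* Surjectivity shows that the $f_i$ have no common zero. Let $\mathcal E$ be the kernel of the surjection $\mathcal O(e)^N\to\mathcal O(de)$ given by the $(\partial_iF)(f)$. By the Euler sequence, $f^*T_X=\mathcal E/\mathcal O$. Since $H^1(\mathcal E(-s))=\operatorname{coker}\mu_f=0$, also $H^1(f^*T_X(-s))=0$. So every summand of $f^*T_X$ has degree at least $s-1$. ∎

## 3. Fermat hypersurfaces

It suffices to prove Theorem A for $n=d$. Indeed, that Fermat hypersurface is a smooth linear section of the larger ones, with normal bundle $\mathcal O(1)^{n-d}$, so its very free curves remain very free.

We use classical apolarity.

**Lemma 2.** *Let $T=cQ-1$, where $Q\ge1$ is a power of $p$ and $1\le c<p$. Let $\ell_1,\dots,\ell_u$ be pairwise non-proportional linear forms in $x,y$. If $1\le h\le T+1$ and $uh>T$, then the ideal $(\ell_1^{T+1-h},\dots,\ell_u^{T+1-h})$ contains all forms of degree $T$.*

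*Proof.* Let $\lambda\in S_T^*$ annihilate the degree $T$ part of the ideal. Consider the binary form $P(\ell)=\lambda(\ell^T)$ of degree $T$ on $S_1$. The expansion
$$P(\ell_i+z\ell)=\sum_j\binom Tj z^j\lambda(\ell_i^{T-j}\ell^j)$$
shows that $P$ vanishes to order at least $h$ at each $[\ell_i]$. Hence $P=0$. By Lucas's theorem, no $\binom Tj$ with $0\le j\le T$ is divisible by $p$. So $\lambda=0$. ∎

### The case $d=q+1$

Put $Q=q^3$ and $m=(Q+1)/d=q^2-q+1$. Then $m\ge d\ge3$. Choose distinct $a_0,\dots,a_d\in\mathbb F_Q$, and put
$$\ell_i=x+a_iy,\qquad c_i=\prod_{j\ne i}(a_i-a_j)^{-1}.$$
Lagrange interpolation gives $\sum_i c_ia_i^j=0$ for $j=0,1,2$. Therefore
$$\sum_i c_i\ell_i^{Q+1}=\sum_i c_i(x^Q+a_iy^Q)(x+a_iy)=0.$$
This describes a line on an extremal hypersurface of degree $Q+1$. The forms $f_i=c_i^{1/d}\ell_i^m$ then satisfy $\sum f_i^d=0$.

Apply Lemma 2 with $T=Q-1=dm-2$ and $h=m-1$. Here $T+1-h=(d-1)m$, and $(d+1)h>T$ because $m\ge d$. So the ideal $(f_i^{d-1})$ contains $S_{dm-2}$. By Lemma 1, $f$ is very free of degree $m$.

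### The case $d>p$

Let $q$ be the largest power of $p$ not exceeding $d$. Write $d=cq+r$ with $1\le c<p$ and $0<r<q$.

We move the leading $p$-adic digit of $d$ far to the left. Choose a power $Q$ of $p$ with $Q\equiv q\pmod d$, and put
$$e=cQ+r,\qquad m=e/d\in\mathbb Z.$$
Take $Q$ so large that $m\ge dr$.

For a $d$-th root of unity $\zeta$, expand
$$(x+\zeta y)^e=(x^Q+\zeta^qy^Q)^c(x+\zeta y)^r.$$
The powers of $\zeta$ that occur are $\zeta^{iq+j}$ with $0\le i\le c$ and $0\le j\le r$. Since $0\le iq+j\le d$, we have $iq+j\equiv1\pmod d$ only for $(i,j)=(0,1)$. Thus
$$\sum_{\zeta^d=1}\zeta^{-1}(x+\zeta y)^e=dr\,x^{e-1}y. \tag{1}$$

Substitute $x=\sigma^d$ and $y=\tau^d$. Choose constants with $\gamma_\zeta^d=\zeta^{-1}$ and $\gamma_0^d=-dr\ne0$, and set
$$f_\zeta=\gamma_\zeta(\sigma^d+\zeta\tau^d)^m,\qquad f_0=\gamma_0\,\sigma^{e-1}\tau.$$
These are $d+1$ forms of degree $e$, and by (1) their $d$-th powers sum to zero.

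Let $I\subset K[\sigma,\tau]$ be generated by their $(d-1)$-st powers. By Lemma 1, it suffices to show that $I$ contains all forms of degree $de-2$.

The ideal $I$ contains each $(x+\zeta y)^{e-m}$. It also contains $\tau^{d-1}x^{e-m}=(\sigma^e\tau)^{d-1}$. Apply Lemma 2 to the $d+1$ linear forms $x$ and $x+\zeta y$, with
$$T=cQ-1=e-r-1,\qquad h=m-r.$$
Then $T+1-h=e-m$, and $(d+1)h>T$ is equivalent to $m\ge dr$. Since $T\le e-2$, we obtain
$$\tau^{d-1}(x,y)^{e-2}\subset I.$$

If $a+b=de-d-1$, then $\lfloor a/d\rfloor+\lfloor b/d\rfloor\ge e-3+1/d$, so $\sigma^a\tau^b\in(x,y)^{e-2}$. Hence $I$ contains every form of degree $de-2$ that is divisible by $\tau^{d-1}$.

The remaining monomials are $\sigma^{de-2-b}\tau^b$ with $b\le d-2$. Each is congruent modulo $\tau^d$ to $\sigma^{e-2-b}\tau^b(x+y)^{e-m}\in I$, so it also lies in $I$. Thus $f$ is very free.

### The case $d<p$

Here $\sum_\zeta\zeta^{-1}(x+\zeta y)^d=d^2x^{d-1}y$. Define $f$ as above, with $m=1$, $e=d$ and $\gamma_0^d=-d^2$.

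Lemma 2, applied to the $d$ forms $x+\zeta y$ with $T=d-1$ and $h=1$, gives $(x,y)^{d-1}\subset I$. Every monomial of degree $d^2-1$ in $\sigma,\tau$ lies in $(x,y)^{d-1}$. So $f$ is free by Lemma 1.

Tian [Ti] proved that a smooth Fano complete intersection of dimension at least $3$ with a free curve is SRC. This covers $d\ge4$. For $d=2,3$, the hypersurface is a conic or a cubic surface, so it is rational and SRC. Theorem A is proved. ∎

## 4. The rank estimate

In this section $G=(G_1,\dots,G_N)$ is any tuple of forms of degree $\delta=d-1$ on $K^N$. Let $\nu>0$ be the codimension of its zero locus.

Identify $S_m$ with the polynomials in $t$ of degree at most $m$, and write $[t^j]$ for coefficient extraction. Fix $s\in\{0,2\}$ and $e\ge s$. Put $V=S_e^N$ and $D=de-s$. For $\alpha=\sum_{j=0}^D\alpha_j[t^j]\in S_D^*$, define
$$B_\alpha=\{f\in V:\ \alpha(g\,G_i(f))=0\text{ for all }i\text{ and all }g\in S_{e-s}\},$$
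$$\rho_s(\alpha)=\operatorname{codim}_VB_\alpha,\qquad Z_c=\{\alpha:\rho_s(\alpha)\le c\}.$$

We use two standard facts about closed affine cones. Their dimension is upper semicontinuous in families. Also, the codimension of an intersection is at most the sum of the codimensions, because all components contain $0$. It follows that $Z_c$ is a closed cone and that $Z_c+Z_c\subset Z_{2c}$.

For the Frobenius form $\sum x_i^{q+1}$ and its gradient $G_i=x_i^q$, the number $\rho_s(\alpha)$ is $N$ times the rank of the matrix $(\alpha_{qk+l})_{k,l}$. The next definition singles out the "diagonals" of this matrix that can be used for every $G$.

A *chain* of length $m$ is a sequence of integer pairs $(k_i,l_i)$ with
$$0\le k_1<\dots<k_m\le e,\qquad 0\le l_1<\dots<l_m\le e-s.$$
Its *values* are the distinct integers $j_i=\delta k_i+l_i$.

**Lemma 3.** *Put $b=\delta+s$ and suppose $e\ge2b$. For every $J\subset\{0,\dots,D\}$, there is a chain with all values in $J$ and of length at least*
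$$\frac{|J|}{d}\Big(1-\frac b{e+2-b}\Big).$$

*Proof.* For $0\le h\le e+1-b$ and $0\le r\le\delta$, the pairs
$$(k,k+r)\quad(0\le k<h),\qquad (k,k+r-b)\quad(h+b\le k\le e)$$
form a chain. For fixed $h$, the values of these $d$ chains cover $\{0,\dots,D\}$, except for the interval $I_h=[dh,\ dh+\delta b-1]$.

Each integer lies in at most $b$ of the $I_h$. So some $h$ satisfies $|J\cap I_h|\le b|J|/(e+2-b)$. For this $h$, take the chain with the most values in $J$ and discard its other pairs. ∎

Let $\varepsilon\in K^*$ act on $S_D^*$ by $(\varepsilon\cdot\alpha)_j=\varepsilon^{j^2}\alpha_j$. For an irreducible closed cone $Z\subset S_D^*$, let
$$\mathcal Z=\overline{\{(\varepsilon,\varepsilon\cdot\alpha):\varepsilon\ne0,\ \alpha\in Z\}}\subset\mathbb A^1\times S_D^*,$$
and let $Z^{\lim}$ be its fibre over $\varepsilon=0$.

**Lemma 4.** *Some point of $Z^{\lim}$ has at least $\dim Z$ nonzero coordinates.*

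*Proof.* The variety $\mathcal Z$ is irreducible of dimension $\dim Z+1$ and contains $(0,0)$. So $\dim Z^{\lim}=\dim Z$. Thus $Z^{\lim}$ is not contained in the union of the coordinate subspaces of smaller dimension. ∎

The key point is that this single degeneration works for all chains.

**Proposition 5.** *Suppose $Z\subset Z_c$ and $a\in Z^{\lim}$. If a chain of length $m$ has $a_{j_i}\ne0$ for all $i$, then $\nu m\le c$.*

*Proof.* Define integers by $y_1=0$ and
$$y_{i+1}-y_i=(k_i+k_{i+1})(l_{i+1}-l_i),$$
$$u_i=\delta k_i^2+2k_il_i-y_i,\qquad v_i=l_i^2+\delta y_i.$$
Direct expansion gives
$$\delta u_h+v_i-(\delta k_h+l_i)^2=\delta\,w(h,i),\qquad w(h,i):=y_i-y_h-2k_h(l_i-l_h). \tag{2}$$
Clearly $w(i,i)=0$. For $h\ne i$ we have $w(h,i)>0$, because
$$w(h,i)=\begin{cases}\displaystyle\sum_{r=h}^{i-1}(k_r+k_{r+1}-2k_h)(l_{r+1}-l_r)&\text{if }h<i,\\[3mm]\displaystyle\sum_{r=i}^{h-1}(2k_h-k_r-k_{r+1})(l_{r+1}-l_r)&\text{if }h>i.\end{cases}$$

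For $x=(x_1,\dots,x_m)\in(K^N)^m$, put $f_{\varepsilon,x}=\sum_h\varepsilon^{u_h}t^{k_h}x_h\in V$. For $z\in S_D^*$ and $1\le i\le m$, define the $K^N$-valued expression
$$P_i(\varepsilon,z;x)=\sum_{j=0}^D z_j\,\varepsilon^{v_i-j^2}\,[t^j]\big(t^{l_i}G(f_{\varepsilon,x})\big).$$
It is homogeneous of degree $\delta$ in $x$.

Consider a monomial of $P_i$ whose $\delta$ factors are coordinates of $x_{h_1},\dots,x_{h_\delta}$. It occurs with $j=k_{h_1}+\dots+k_{h_\delta}+l_i$. This $j$ is the mean of the $\delta$ numbers $\delta k_{h_r}+l_i$. By convexity of the square and (2), the exponent of $\varepsilon$ in this monomial is
$$\sum_ru_{h_r}+v_i-j^2\ \ge\ \frac1\delta\sum_r\big(\delta u_{h_r}+v_i-(\delta k_{h_r}+l_i)^2\big)=\sum_rw(h_r,i).$$
The exponent is therefore positive unless every $h_r$ equals $i$, and in that case it is zero. So $P_i$ is a polynomial in $\varepsilon$, and all cross terms vanish at $\varepsilon=0$:
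$$P_i(0,z;x)=z_{j_i}\,G(x_i). \tag{3}$$

Let $Y(\varepsilon,z)\subset(K^N)^m$ be the cone $P_1=\dots=P_m=0$. If $\varepsilon\ne0$ and $z=\varepsilon\cdot\alpha$ with $\alpha\in Z$, then
$$P_i=\varepsilon^{v_i}\,\alpha\big(t^{l_i}G(f_{\varepsilon,x})\big).$$
So $Y(\varepsilon,z)$ contains the preimage of $B_\alpha$ under the linear injection $x\mapsto f_{\varepsilon,x}$. It therefore has codimension at most $c$.

By semicontinuity, the same bound holds at every point of $\mathcal Z$, including $(0,a)$. But (3) shows that $Y(0,a)=\{G=0\}^m$, which has codimension $\nu m$. ∎

**Theorem 6.** *We have $\dim Z_c\le c/\kappa$ for all $c\ge0$, in each of these cases:*

(a) *$e\ge2b$, where $b=d-1+s$, and $\displaystyle\kappa=\frac\nu d\Big(1-\frac b{e+2-b}\Big)$;*

(b) *$s=0$, either $p=0$ or $p>de$, and $\displaystyle\kappa=\frac\nu{2d}$.*

*Proof.* Let $Z$ be an irreducible component of $Z_c$, with its reduced structure, and let $A=\dim Z$.

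(a) Choose $a\in Z^{\lim}$ as in Lemma 4. Apply Lemma 3 to $J=\{j:a_j\ne0\}$. Proposition 5 then gives $\kappa A\le c$.

(b) A tangent vector at a smooth point of $Z$ is a limit of scaled differences of points of $Z$. These differences lie in the closed cone $Z_{2c}$. So $Z_{2c}$ contains a linear subspace of dimension $A$.

The function $\rho_0$ is invariant under the action of $\mathrm{GL}_2$ on binary forms. Hence the $A$-dimensional subspaces contained in $Z_{2c}$ form a nonempty, closed, $\mathrm{GL}_2$-stable subset of a Grassmannian. By Borel's fixed point theorem, one such subspace $L$ is stable under the Borel subgroup fixing $t=0$.

As $p=0$ or $p>D$, the only subspaces of $S_D$ stable under this subgroup are $0$ and the $t^jS_{D-j}$. Thus $L$ is spanned by $[t^0],\dots,[t^{A-1}]$, and $L^{\lim}=L$. Apply Proposition 5 to $L\subset Z_{2c}$ and the chain of pairs $(k,k)$ with $0\le dk<A$. This gives $\nu A/d\le2c$. ∎

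Beheshti, Mukhopadhyay and Riedl [BMR, §4] ask whether certain kernel bundles on $\mathbb P^k$, defined by forms of degree $r\le k$, are globally generated on some rational curve. Theorem 6 answers this for all $k>r$.

**Corollary 7.** *Let $k>r\ge1$, and let $\mathcal K$ be the kernel of a surjection $\mathcal O_{\mathbb P^k}(1)^{k+1}\to\mathcal O_{\mathbb P^k}(r+1)$. Then $f^*\mathcal K$ is ample for a general $f:\mathbb P^1\to\mathbb P^k$ of large degree.*

*Proof.* Let $G$ define the surjection, and take $s=2$. Then $\nu=k+1>d=r+1$, so $\kappa\ge1$ for large $e$. The pairs $(f,[\alpha])$ with $\alpha\ne0$, $\rho_2(\alpha)=c$ and $f\in B_\alpha$ form a set of dimension at most $(c-1)+(\dim V-c)<\dim V$. So a general $f$ lies in no $B_\alpha$ with $\alpha\ne0$. This says that $H^1(f^*\mathcal K\otimes\mathcal O_{\mathbb P^1}(-2))=0$. ∎

## 5. Proofs of Theorems B and C

Now take $G=\nabla F$. Since $X$ is smooth, the cone $\{\nabla F=0\}$ meets $\{F=0\}$ only at $0$. Hence $\nu\ge n$. If $p\nmid d$, Euler's formula gives $\nu=n+1$.

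Put
$$M_e=\{f\in V:F(f)=0\},\qquad E=N(e+1)-(de+1).$$
The cone $M_e$ is cut out by $de+1$ equations, so each of its components has dimension at least $E$. For $e\ge2$, let $\Sigma_e\subset M_e$ be the closed subset where the map $\mu_f$ of Lemma 1, with $s=2$, is not surjective.

**Proposition 8.**

(i) *If Theorem 6 applies with $s=0$ and $\kappa>2$, then $M_e$ is irreducible of dimension $E$.*

(ii) *If Theorem 6(a) applies with $\kappa\ge3$ for both $s=0$ and $s=2$, then $\dim\Sigma_e<E$.*

We use the following theorem of Hooley and Katz [Ho]; see also [GL]. Let $Y$ be a projective hypersurface of degree $d$ and dimension $u$ over $\mathbb F_q$. Suppose its singular locus has dimension at most $\sigma$, where $-1\le\sigma\le u-2$. Then
$$\#Y(\mathbb F_q)=\#\mathbb P^u(\mathbb F_q)+O_{u,d}\big(q^{(u+\sigma+1)/2}\big).$$
There is no restriction on the characteristic.

Fix a nontrivial additive character $\psi$ of $\mathbb F_q$.

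**Lemma 9.** *Let $\Psi$ be a form of degree $d$ in $m$ variables over $\mathbb F_q$, and suppose $\{\nabla\Psi=0\}$ has codimension at least $r$. Then*
$$\frac1{q-1}\sum_{\lambda\in\mathbb F_q^*}\ \sum_{z\in\mathbb F_q^m}\psi(\lambda\Psi(z))=O_{m,d}(q^{m-r/2}).$$

*Proof.* The left side equals $(q\,\#\{\Psi=0\}-q^m)/(q-1)$. The case $r=0$ is trivial. For $r=1,2$, use $\#\{\Psi=0\}\le dq^{m-1}$. For $r\ge3$, the Hooley–Katz theorem with $u=m-2$ and $\sigma=m-r-1$ gives $\#\{\Psi=0\}=q^{m-1}+O(q^{m-r/2})$. ∎

*Proof of Proposition 8.*

**Reduction to a finite field.** The coefficients of $F$ generate a finitely generated subring $R\subset K$. Over a dense open subset of $\operatorname{Spec}R$, the following are constant on geometric fibres: $\nu$, the dimensions of $M_e$ and $\Sigma_e$, and the number of irreducible components of $M_e$. Choose a closed point of this subset. If $p=0$, choose it with residue characteristic greater than $de$. The hypotheses persist, so we may assume that $F$ is defined over a finite field.

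Let $\mathbb F_q$ range over the finite extensions of this field. All points and functionals below are $\mathbb F_q$-rational, and implied constants are independent of $q,\alpha,\beta$. We use the standard bound $O(q^{\dim Y})$ for the number of points on an affine variety $Y$. Its constant depends only on the ambient dimension and on the number and degrees of the defining equations.

**Part (i).** For $\beta\in S_{de}^*$, the critical locus of the form $f\mapsto\beta(F(f))$ is $B_\beta$. By orthogonality,
$$\#M_e=q^{-(de+1)}\sum_\beta\sum_{f\in V}\psi\big(\beta(F(f))\big).$$
The term $\beta=0$ contributes $q^E$. By Theorem 6, each $\beta\ne0$ has $\rho_0(\beta)\ge1$, and there are $O(q^{r/\kappa})$ functionals with $\rho_0(\beta)=r$. Average over scalar multiples of $\beta$ and apply Lemma 9:
$$\#M_e=q^E\Big(1+O\Big(\sum_{r=1}^{\dim V}q^{r/\kappa-r/2}\Big)\Big)=q^E(1+o(1)).$$
By the Lang–Weil estimate, $M_e$ has dimension $E$ and exactly one geometric component of that dimension. It has no smaller components, so it is irreducible.

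**Part (ii).** For $\alpha\in S_{de-2}^*$ and $\beta\in S_{de}^*$, put
$$T(\alpha,\beta)=\frac1{q-1}\sum_{\lambda\ne0}\ \sum_{f\in B_\alpha}\psi\big(\lambda\beta(F(f))\big).$$
Orthogonality gives
$$\#(M_e\cap B_\alpha)=q^{-(de+1)}\sum_\beta T(\alpha,\beta). \tag{4}$$

We bound $T$ in two ways. Counting the points of $B_\alpha$ gives
$$T(\alpha,\beta)=O\big(q^{\dim V-\rho_2(\alpha)}\big). \tag{5}$$

For the second bound, put $V'=S_{e-2}^N$ and consider the following form of degree $d$ on $V\times V'$:
$$\Psi(f,g)=\beta(F(f))+\alpha(\mu_f(g)).$$
Summing first over $g$ shows that the left side of Lemma 9 for $\Psi$ equals $q^{\dim V'}T(\alpha,\beta)$.

If $(f,0)$ is a critical point of $\Psi$, then $f\in B_\beta$. The critical locus is a cone, so its dimension is at most $\dim B_\beta+\dim V'$. Its codimension is thus at least $\rho_0(\beta)$, and Lemma 9 gives
$$T(\alpha,\beta)=O\big(q^{\dim V-\rho_0(\beta)/2}\big). \tag{6}$$

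Take the geometric mean of (5) and (6) with weights $\frac13$ and $\frac23$:
$$T(\alpha,\beta)=O\big(q^{\dim V-\rho_2(\alpha)/3-\rho_0(\beta)/3}\big).$$
Since $\kappa\ge3$, Theorem 6 shows that $\sum_\alpha q^{-\rho_2(\alpha)/3}$ and $\sum_\beta q^{-\rho_0(\beta)/3}$ are both $O(1)$. Summing (4) over $\alpha$ therefore gives
$$\sum_\alpha\#(M_e\cap B_\alpha)=O(q^E).$$

Now $f\in B_\alpha$ exactly when $\alpha$ annihilates the image of $\mu_f$. So each $f\in\Sigma_e(\mathbb F_q)$ is counted at least $q$ times on the left. Hence $\#\Sigma_e=O(q^{E-1})$, and Lang–Weil gives $\dim\Sigma_e\le E-1$. ∎

*Proof of Theorem B.* The hypotheses give $\nu\ge3d+1$. For $s\in\{0,2\}$ we have $b\le d+1$. Since $e\ge3d^2+5d$,
$$e+2-b\ge(3d+1)(d+1).$$
Theorem 6(a) thus applies with
$$\kappa\ge\frac{3d+1}d\Big(1-\frac1{3d+1}\Big)=3.$$
By Proposition 8(ii), $\dim\Sigma_e<E$. The cone $M_e$ is nonempty and all its components have dimension at least $E$. So $M_e\setminus\Sigma_e$ is nonempty and dense in $M_e$. By Lemma 1, its points are very free morphisms of degree $e$. ∎

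*Proof of Theorem C.* In case 1 we have $\nu\ge2d+1$. Take $s=0$, so that $b=d-1$. For $e'\in\{e-1,e\}$,
$$e'+2-b\ge2d^2-d+2>(2d+1)(d-1).$$
So Theorem 6(a) gives $\kappa>2$ in both degrees. In case 2 we have $\nu\ge4d+1$, and Theorem 6(b) gives $\kappa>2$ in every degree.

By Proposition 8(i), in either case $M_e$ is irreducible of dimension $E$, and $\dim M_{e-1}=E-(N-d)$.

A tuple in $M_e$ with a common zero on $\mathbb P^1$ is a linear form times a tuple in $M_{e-1}$. Such tuples form a closed set of dimension at most $E-(N-d)+1<E$. Its complement is therefore nonempty and irreducible. The quotient of this complement by scalars is $\operatorname{Mor}_e(\mathbb P^1,X)$, which thus is irreducible of dimension $E-1=(n+1-d)e+n-1$. ∎

## References

- **[BMR]** R. Beheshti, S. Mukhopadhyay, E. Riedl, *Separable rational connectedness and $k$-plane sections of hypersurfaces*, arXiv:2512.15903.
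- **[BPRS]** A. Brosowsky, J. Page, T. Ryan, K. E. Smith, *Geometry of smooth extremal surfaces*, arXiv:2110.15908.
- **[BS]** T. Browning, W. Sawin, *Free rational curves on low degree hypersurfaces and the circle method*, arXiv:1810.06882.
- **[BV]** T. Browning, P. Vishe, *Rational curves on smooth hypersurfaces of low degree*, Algebra Number Theory 11 (2017).
- **[Ch]** R. Cheng, *Free curves in Fano hypersurfaces must have high degree*, arXiv:2404.17341.
- **[Co]** D. Conduché, *Courbes rationnelles et hypersurfaces de l'espace projectif*, thesis, Strasbourg, 2006.
- **[GL]** S. Ghorpade, G. Lachaud, *Étale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields*, Mosc. Math. J. 2 (2002), 589–631.
- **[HL]** M. Hase-Liu, *Birch's theorem over function fields with quadratically many variables*, arXiv:2608.27285.
- **[Ho]** C. Hooley, *On the number of points on a complete intersection over a finite field*, with an appendix by N. Katz, J. Number Theory 38 (1991).
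- **[LT]** B. Lehmann, S. Tanimoto, *Geometric Manin's conjecture in characteristic $p$*, arXiv:2601.09227.
- **[Pu]** T. Pugin, *An algebraic circle method*, thesis, Columbia University, 2011.
- **[RY]** E. Riedl, D. Yang, *Kontsevich spaces of rational curves on Fano hypersurfaces*, J. Reine Angew. Math. 748 (2019).
- **[Sa]** W. Sawin, *The asymptotic in Waring's problem over function fields via a singular locus in the circle method*, Geom. Funct. Anal. 36 (2026), 642–706.
- **[Sh]** M. Shen, *Rational curves on Fermat hypersurfaces*, arXiv:1111.5657.
- **[STZ]** J. Starr, Z. Tian, R. Zong, *Weak approximation for Fano complete intersections in positive characteristic*, arXiv:1811.02466.
- **[Ti]** Z. Tian, *Separable rational connectedness and stability*, arXiv:1312.4238.
- **[WW]** J. Waldron, J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924.
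- **[Zh]** Y. Zhu, *Fano hypersurfaces in positive characteristic*, preprint 2011, published 2024.
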